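\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\def\E{\mathbb E}\def\P{\mathbb P}\def\eps{\varepsilon}
\def\OPT{{\sf OPT}}\def\TV{{\rm TV}}\def\de{{\rm d}}
\def\bsigma{{\boldsymbol\sigma}}\def\bb{{\boldsymbol b}}\def\bz{{\boldsymbol z}}
\def\by{{\boldsymbol y}}\def\bx{{\boldsymbol x}}\def\be{{\boldsymbol e}}
\def\bg{{\boldsymbol g}}\def\bS{{\boldsymbol S}}\def\bG{{\boldsymbol G}}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cN{\mathcal N}
\def\cS{\mathcal S}\def\cZ{\mathcal Z}\def\one{{\bf 1}}

\title{Hardness of Optimizing Diluted Spin Glasses}
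\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diluted $p$-spin model, or random Max-$p$-XOR, is a Hamiltonian on $\{\pm1\}^N$ with $\alpha N$ random interactions of order $p$. For $p\ge3$ its near ground states are believed to be hard to find. The evidence so far consists of lower bounds for local, Lipschitz and other stable algorithms. We prove a lower bound for all algorithms, assuming the exponential hardness of sparse learning parity with noise (LPN).

Under this assumption, for every $p\ge 3$, a polynomial-time approximation scheme exists if and only if $\alpha$ is at most the satisfiability threshold. Above the threshold there is an $\eps>0$ such that any algorithm running in time $2^{\eps N}$ comes within $\eps N$ of the ground state energy with probability at most $2^{-\eps N}$.

The reduction is unconditional, and applies to any frustrated model with independent interactions and symmetric discrete couplings. It rests on a property shared by all near-optimal algorithms, however unstable. There is an input around which the output keeps a constant correlation with a fixed configuration under noise of rate $\eta$, with probability $e^{-o(\eta)N}$.
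\end{abstract}

\section{Introduction}

Let $S_1,\dots,S_M$, $M=\lfloor\alpha N\rfloor$, be independent uniformly random subsets of $[N]$ of size $p$, and let $J_1,\dots,J_M$ be independent uniform signs. The diluted $p$-spin model is the optimization problem
\begin{equation}\label{eq:H}
\OPT_N=\frac1N\max_{\bsigma\in\Sigma_N}H_N(\bsigma),\qquad
H_N(\bsigma)=\sum_{a=1}^MJ_a\,\bsigma^{S_a},\qquad \bsigma^S=\prod_{i\in S}\sigma_i,
\end{equation}
where $\Sigma_N=\{\pm1\}^N$. An \emph{approximation scheme} provides, for each $\eps>0$, an efficient algorithm whose output satisfies $H_N(\bsigma)/N\ge\OPT_N-\eps$ with high probability. We ask when one exists. In the worst case the problem is NP-hard to approximate for $p\ge3$ \cite{Has01}, but this says nothing about random instances.

As $\alpha\to\infty$, the optimum divided by $\sqrt\alpha$ approaches the ground state energy of the fully connected Ising $p$-spin model \cite{Sen18,CGPR19}. For fully connected models, El Alaoui, Montanari and Sellke \cite{AMS21}, building on \cite{Mon19}, found the best energy that incremental message passing can reach. It is given by an extension of the Parisi formula, and it equals the optimum when there is no overlap gap. They suggested that their value marks a computational threshold. In particular, one expects no approximation scheme for pure models with $p\ge3$.

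This expectation has been confirmed for wide classes of algorithms, all of which are stable under small changes of the input. For the model \eqref{eq:H} such results cannot be the last word. Gaussian elimination is unstable, and it finds an exact ground state whenever all interactions can be satisfied, including at densities where the solutions are split into distant clusters. One would like a reduction from a problem whose hardness is accepted on independent grounds. The usual candidates are planted problems, and the difficulty is that \eqref{eq:H} has nothing planted in it.

We give such a reduction. The results are as follows.
\begin{enumerate}
\item Assume that sparse LPN with noise rate $\eta$ has security $2^{\Omega(\eta N)}$. Then, for every $p\ge3$, an approximation scheme exists exactly when $\alpha\le\alpha_p$, the satisfiability threshold. Above $\alpha_p$, even time $2^{\eps N}$ and success probability $2^{-\eps N}$ are ruled out (Theorem \ref{thm:main}).
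\item Unconditionally, and for any distribution of the sets $S_a$ that makes the model frustrated, an approximation scheme yields an attack on the corresponding LPN problem with exponent $o(\eta)$ (Theorem \ref{thm:reduction}).
\item The reduction follows from a structural fact. Every near-optimal algorithm, efficient or not, has an \emph{anchor}: an input around which it retains a trace of noise stability (Theorem \ref{thm:anchor}).
\end{enumerate}
The first result is conditional, as it must be unless one proves ${\sf P}\ne{\sf NP}$. Our gap $\eps$ is tiny and depends on $\alpha$. Thus we show that efficient algorithms stop strictly below the optimum, but we do not locate where they stop, and we do not treat the fully connected model.

\subsection{Further background}

The overlap gap method was introduced in \cite{GS17}. For \eqref{eq:H} with even $p\ge4$ and large $\alpha$, it shows that local algorithms are suboptimal \cite{CGPR19}. It was extended to low-degree polynomials in \cite{GJW20}. For even mixed models, Huang and Sellke \cite{HS21} proved that Lipschitz algorithms cannot exceed the value of \cite{AMS21}. This was transferred to sparse problems of large degree in \cite{JMSS22}, and matching algorithms appear in \cite{CHM23}. Recent work on random Max-$p$-XOR treats stable quantum algorithms \cite{AGL25} and stable samplers \cite{ZSSJ26}. In the other direction, full replica symmetry breaking has now been established for the Sherrington--Kirkpatrick model \cite{Lop26,Che26}.

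Average-case reductions mostly relate planted problems to one another (see \cite{BH26} for noisy XOR), or concern refutation \cite{Fei02}. For unplanted search, Vafa and Vaikuntanathan \cite{VV25} derived hardness of number partitioning and of the symmetric perceptron from lattice problems, in regimes where the margin vanishes. We know of no earlier reduction to finding near ground states of an Ising $p$-spin model.

A classical link between planted and unplanted problems is quiet planting \cite{JP00,AC08,KZ09}. In \eqref{eq:H}, the standard quiet planting produces a configuration that is typical at a positive temperature. Such a configuration need not be related to any ground state. We use the hypothetical algorithm itself to do the planting, and need no information on the geometry of the landscape.

Several ingredients are borrowed. Revealing random observations of a configuration is the pinning method of \cite{Mon08,RT12}. Constraining near-optimal states by perturbing the disorder goes back to \cite{Cha09}. We use Marton's sequential coupling \cite{Mar86} and reverse hypercontractivity \cite{MOS13}. Positivity arguments for reversible chains, similar to the one in Lemma \ref{lem:window}, appear in \cite{HS25}.

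\subsection{Notations}

Products of sign vectors are coordinatewise. For $\bS=(S_a)_a$ we write $\bsigma^{\bS}=(\bsigma^{S_a})_a$. The vector $\bz$ with coordinate $a$ flipped is $\bz^a$, and with the set $D$ flipped is $\bz^D$.

\emph{Noise of intensity} $(t_a)_a$ is the random vector with independent coordinates $(-1)^{{\rm Poisson}(t_a)}$. Intensities add when independent noises are multiplied. A coordinate of intensity $t\le1/2$ equals $-1$ with probability $(1-e^{-2t})/2\in[t/2,t]$.

Logarithms are natural, $I(\cdot\,;\cdot\mid\cdot)$ is conditional mutual information, and $\TV$ is total variation distance. Algorithms are randomized, and time bounds hold for all inputs once $N$ is large. Elementary random variables are sampled to $N^2$ bits. The resulting errors are negligible and will be ignored.

\section{Hardness}

We work in a more general model. The sets $S_a$ are i.i.d.\ from a law $\nu=\nu_N$ on subsets of $[N]$ that can be sampled in polynomial time. The couplings are $J_a=w_ab_a$. Here the $b_a$ are uniform signs, and the $w_a$ are i.i.d.\ from a fixed law on $(0,1]$ with finitely many rational atoms and rational masses. All these variables are independent. The \emph{$p$-spin model} is the case in which $\nu$ is uniform on sets of size $p$.

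Write $\bG=(S_a,w_a)_{a\le M}$. The violated weight of $\bsigma$ is
\[
V(\bsigma;\bb)=\sum_{a\le M}w_a\one\{b_a\bsigma^{S_a}=-1\}=\frac12\Big(\sum_aw_a-H_N(\bsigma)\Big).
\]
Let $U_m$ be the expectation of $\min_\bsigma V$ for an instance with $m$ interactions on $N$ spins. The model is \emph{frustrated} if $\liminf_{N}U_M/M>0$.

\subsection{The threshold for approximation schemes}

An instance of sparse LPN at density $\alpha'$ and noise rate $\eta$ consists of $\lfloor\alpha'N\rfloor$ i.i.d.\ sets $S_a\sim\nu$ and the labels
\[
y_a=\bx^{S_a}e_a .
\]
The secret $\bx\in\Sigma_N$ is uniform, and the $e_a$ are i.i.d.\ signs with $\P(e_a=-1)=\eta$. The \emph{advantage} of a test on the hypergraph $\bS$ is its acceptance probability on these labels minus its acceptance probability on uniform labels, both conditional on $\bS$.

\begin{assumption}[Exponential hardness of sparse LPN]\label{ass:lpn}
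Let $\nu$ be uniform on sets of size $p\ge 3$. The assumption at $(p,\alpha')$ states that there are $c_*,\eta_*>0$ with the following property. For each $\eta\in(0,\eta_*)$, every test running in time $2^{c_*\eta N}$ has advantage at most $2^{-c_*\eta N}$, with probability $1-o(1)$ over $\bS$.
\end{assumption}

\begin{remark}
Sparse LPN with linearly many samples was proposed in \cite{Ale03} and is widely used in cryptography. Versions in which both time and inverse advantage are exponential appear for instance in \cite{ADI17}. The linear dependence on $\eta$ is the prediction of the linear test heuristic \cite{CRR21}. Indeed, with high probability, any nonempty family of the $S_a$ that covers every vertex an even number of times has at least $\delta N$ members, for some $\delta(p,\alpha')>0$. Expanding a test $f$ in Fourier series then bounds its advantage by $\|\hat f\|_1e^{-2\delta\eta N}$. Conversely, Prange's attack \cite{Pra62} guesses that a maximal linearly independent set of equations is noiseless, and is right with probability at least $(1-\eta)^N$. So the assumption says that this attack is optimal up to a constant factor in the exponent. The attacks of \cite{BLRS26} concern specially constructed hypergraphs, not random ones.
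\end{remark}

We use the following description of the satisfiability threshold \cite{DM02,DGM10,PS16}. For $p\ge3$ there is $\alpha_p\in(0,1)$, with $\alpha_3\approx0.918$, such that the following hold with high probability. If $\alpha<\alpha_p$, the equations $\bsigma^{S_a}=b_a$ have a solution. If $\alpha>\alpha_p$, the $2$-core of the hypergraph has at least $\omega N$ more edges than vertices, for some $\omega(p,\alpha)>0$.

\begin{theorem}\label{thm:main}
Consider the $p$-spin model with $p\ge3$.
\begin{itemize}
\item[$(a)$] If $\alpha\le\alpha_p$, then for each $\eps>0$ a polynomial-time algorithm outputs $\bsigma$ with $H_N(\bsigma)/N\ge\OPT_N-\eps$, with high probability.
\item[$(b)$] If $\alpha>\alpha_p$ and Assumption \ref{ass:lpn} holds at $(p,\alpha')$ for some $\alpha'>\alpha$, then there is $\eps>0$ such that the output $\bsigma$ of any algorithm running in time $2^{\eps N}$ satisfies, for all large $N$,
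\[
\P\big(H_N(\bsigma)/N\ge\OPT_N-\eps\big)\le2^{-\eps N}.
\]
\end{itemize}
\end{theorem}

Part $(a)$ is just Gaussian elimination, and is included to show that $(b)$ is sharp in $\alpha$.

\begin{remark}
The reduction only runs the algorithm on classical inputs and reads its outputs. Hence $(b)$ also holds for quantum algorithms, if Assumption \ref{ass:lpn} holds for quantum tests.
\end{remark}

\subsection{The reduction}

\begin{theorem}\label{thm:reduction}
Consider any frustrated model of density $\alpha$, and let $\alpha'>\alpha$ and $\kappa,\eta_*>0$. There is $\eps>0$ for which the following holds. Suppose that an algorithm running in time $2^{\eps N}$ satisfies
\begin{equation}\label{eq:weak}
\P\big(H_N(\bsigma)/N\ge\E\,\OPT_N-\eps\big)\ge2^{-\eps N}
\end{equation}
for infinitely many $N$. Then there are $\eta\in(0,\eta_*)$, $c>0$, and a test for sparse LPN with the same $\nu$, density $\alpha'$ and noise rate $\eta$, such that:
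\begin{itemize}
\item the test runs in time $2^{\kappa\eta N}$;
\item for infinitely many $N$, its advantage is at least $2^{-\kappa\eta N}$ with probability at least $c$ over $\bS$.
\end{itemize}
\end{theorem}

In coding terms, $\bsigma\mapsto\bsigma^\bS$ is a linear code with i.i.d.\ rows. The theorem says that near-optimal lossy compression with this code allows one to detect its noisy codewords at an exponent $o(\eta)$.

The reduction uses gauge symmetry. Multiply a sign vector $\bb_*$ of our choice by the labels $\by$. The product is the instance $\bb_*\be$, up to the unknown change of variables $\bsigma\mapsto\bx\bsigma$. If we could predict the output of the algorithm on $\bb_*\be$, we would learn something about $\bx$. Making the prediction succeed with probability $e^{-O(\eta)N}$ would be of no use, since Prange's attack does as well. We need an exponent $o(\eta)$, and for this $\bb_*$ has to be prepared in advance to offset the noise.

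To measure the prediction, define the overlap
\[
R(\bsigma,\bsigma')=\E_{S\sim\nu}\big[\bsigma^S\bsigma'^S\big]=\langle\phi(\bsigma),\phi(\bsigma')\rangle,
\]
where $\phi(\bsigma)$ is the unit vector $S\mapsto\bsigma^S$ of $L^2(\nu)$.

\begin{theorem}[Anchors]\label{thm:anchor}
For all $u\in(0,1/2]$ and $\kappa\in(0,1)$ there are $\rho,c>0$ such that, for every $\eta_*>0$, there exist $\delta>0$, a finite set $\cH\subset(0,\eta_*)$ and a sampling procedure with the following property.

Let $N$ be large, let $U_M\ge uM$, and let $\cA$ be any randomized map from instances to $\Sigma_N$ such that
\begin{equation}\label{eq:nearopt}
\E\,V(\cA(\bG,\bb);\bb)\le U_M+\delta M .
\end{equation}
Given $\bG$, the procedure outputs a pair $(\bb_*,\bsigma_*)$, using at most $e^{\kappa(\min\cH)M}$ operations and calls to $\cA$. For some $\eta\in\cH$, with probability at least $c$ over $\bS$,
\begin{equation}\label{eq:anchor}
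\P\Big(R\big(\cA(\bG,\bb_*\be),\bsigma_*\big)\ge\rho\;\Big|\;\bS\Big)\ge e^{-\kappa\eta M}.
\end{equation}
Here $\be$ is an independent vector of i.i.d.\ signs with $\P(e_a=-1)=\eta$.
\end{theorem}

It is essential that $\rho$ does not depend on $\eta_*$. The theorem is proved in Section \ref{sec:anchor}, and Theorems \ref{thm:main} and \ref{thm:reduction} are deduced in Section \ref{sec:reduction}.

The strategy is as follows. We construct a stationary process in which the signs flip at bounded rates, almost always at least one, while the output of $\cA$ retains some memory. Frustration is what forces this memory. By a pigeonhole argument over time scales, there is a window in which the integrated rates can be predicted from the past. In that window the evolution is comparable to product noise. We split this noise into a part of constant intensity, which will be supplied by LPN, and a predictable part, which goes into $\bb_*$.

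\section{A reversible process driven by the algorithm}\label{sec:process}

\subsection{Parameters}

By decreasing $u$ we may assume it is rational. Choose successively a rational $\Lambda>e$, a number $\zeta\in(0,1)$, and integers $h_0,\ell$ such that
\begin{equation}\label{eq:par1}
\frac{16}{u(\log\Lambda-1)}\le\frac{\kappa u^2}{256},\qquad
6\zeta\log\frac{4\Lambda}{\zeta}\le\frac\kappa{16},\qquad
2^{h_0}\ge\frac{512}{\kappa u^3},\qquad
\ell\ge h_0+\frac{4\Lambda^2}{\zeta^2}.
\end{equation}
Set $L=2^\ell$, $\rho_0=u^2/16$, $\rho_{h+1}=\rho_h^4/2$, and
\[
\rho=\rho_\ell,\qquad c=\rho/(4L).
\]
These numbers depend only on $u$ and $\kappa$. Next, for a rational $\theta\in(0,1)$, let
\begin{equation}\label{eq:par2}
r=\lceil\theta M\rceil,\qquad s=\delta=u\theta/8,\qquad \tau=u^2s/4 .
\end{equation}
Take $\theta$ so small that $\Lambda L\tau\le1/10$ and $L\tau<\eta_*$. Finally let
\[
\cH=\big\{(1-e^{-2\Delta})/2:\ \Delta=2^h\tau,\ h_0\le h<\ell\big\}.
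\]
For large $N$ we have $r\le2\theta M$, and therefore
\begin{equation}\label{eq:r}
r/s\le16M/u,\qquad r\le\kappa\,2^{h_0}\tau M/8 .
\end{equation}

\subsection{Smoothing and pinning}

Define a joint law $\pi$ as follows. Draw an instance $(\bG,\bb)$ and let $\bsigma=\cA(\bG,\bb)$. Let $\bz$ be $\bb$ times noise of intensity $s$. Draw fresh sets $T_1,\dots,T_r\sim\nu$ and form the \emph{pins}
\[
\Pi=(\Pi_j)_{j\le r},\qquad \Pi_j=(T_j,\bsigma^{T_j}).
\]
The dependence on $\bG$ will be left implicit.

Given $\bG$, the vector $\bz$ is uniform. Let $K(\bz,\cdot)$ be the law of $\bsigma$ given $\bz$. To sample from it, one multiplies $\bz$ by noise of intensity $s$ and runs $\cA$. Let $m(\bz,\Pi)$ be the $K(\bz,\cdot)$-probability that a configuration agrees with all pins. The law of $\bsigma$ given $(\bz,\Pi)$ is $K(\bz,\cdot)$ conditioned on this agreement. The density $f_\Pi$ of $\bz$ given $\Pi$, relative to the uniform measure, is proportional to $m(\cdot,\Pi)$. It is strictly positive because $s>0$. Since the signs of the pins take only $2^r$ values,
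\begin{equation}\label{eq:match}
\pi\big(m(\bz,\Pi)<2^{-r}t\big)\le t\qquad\text{for all }t>0 .
\end{equation}

For a positive density $f$ on $\{\pm1\}^M$, define the Fisher information
\[
\cI(f)=\sum_{a\le M}2^{-M}\sum_\bz f(\bz)\log\frac{f(\bz)}{f(\bz^a)} .
\]

\begin{lemma}\label{lem:fisher}
We have $\E\,\cI(f_\Pi)\le r/s$.
\end{lemma}

\begin{proof}
Let $P_t$ be the semigroup of noise of intensity $t$, and let $g$ be the density of $\bb$ given $(\bG,\Pi)$. Then $f_\Pi=P_sg$. The relative entropy of $P_tg$ with respect to the uniform measure has derivative $-\cI(P_tg)$ for $t>0$. Moreover $t\mapsto\cI(P_tg)$ is non-increasing, because $(x,y)\mapsto x\log(x/y)$ is convex and $P_t$ commutes with flips. Hence $s\,\cI(f_\Pi)$ is at most the relative entropy of $g$. The mean of the latter is $I(\bb;\Pi\mid\bG)\le r\log2$.
\end{proof}

\subsection{Choice of the rates}

Given $\Pi$, let coordinate $a$ flip at rate
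\begin{equation}\label{eq:rates}
q_a(\bz)=\psi\Big(\frac{f_\Pi(\bz^a)}{f_\Pi(\bz)}\Big),\qquad
\psi(x)=\begin{cases}\Lambda x& \text{if }x<1/\Lambda,\\ 1&\text{if }1/\Lambda\le x\le1,\\ x\wedge\Lambda&\text{if }x>1.\end{cases}
\end{equation}
Thus $0<q_a\le\Lambda$. Since $\psi(x)=x\psi(1/x)$, these dynamics are reversible for $f_\Pi$. Write $\Psi(x)=x\log x-x+1$.

\begin{lemma}\label{lem:rates}
Under $\pi$,
\[
\E\,q_a\le2,\qquad \E\sum_a\Psi(q_a)\le\frac rs,\qquad \E\sum_a(1-q_a)_+\le\frac{\kappa u^2M}{256}.
\]
\end{lemma}

\begin{proof}
Let $x_a=f_\Pi(\bz^a)/f_\Pi(\bz)$, and take expectations given $(\bG,\Pi)$. Changing variables from $\bz$ to $\bz^a$ gives $\E x_a=1$ and $\E[x_a\log x_a]=\E[-\log x_a]$. Therefore
\[
\sum_a\E\Psi(x_a)=\sum_a\E[x_a-1-\log x_a]=\cI(f_\Pi).
\]
The value $\psi(x)$ lies between $x$ and $1$. So $q_a\le1+x_a$ and $\Psi(q_a)\le\Psi(x_a)$, which with Lemma \ref{lem:fisher} gives the first two bounds. For the third, $q_a<1$ only if $x_a<1/\Lambda$. In that case the non-negative quantity $x_a-1-\log x_a$ exceeds $\log\Lambda-1$. Apply Markov's inequality, \eqref{eq:r} and \eqref{eq:par1}.
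\end{proof}

\subsection{The process}

Start from $X_0=(\bG,\bz(0),\bsigma_0)$ with law $\pi$. Given $X_i=(\bG,\bz(i\tau),\bsigma_i)$, perform one \emph{step}:
\begin{enumerate}
\item Draw fresh pins $\Pi$ from $\bsigma_i$.
\item Run the dynamics \eqref{eq:rates} during $[i\tau,(i+1)\tau]$.
\item Draw $\bsigma_{i+1}$ from the $\pi$-law of $\bsigma$ given $\bG$, $\bz=\bz((i+1)\tau)$ and $\Pi$.
\end{enumerate}
We run $L$ steps, and write $q_a(t)$ for the rate of coordinate $a$ at time $t$.

A step has a symmetric description. Draw $(\bG,\Pi)$ from $\pi$, and then a stationary reversible path $\bz(\cdot)$ with marginal $f_\Pi$. Then draw $\bsigma_i$ and $\bsigma_{i+1}$ independently, each from its conditional law given $\Pi$ and the corresponding endpoint. Hence $(X_i)$ is a stationary Markov chain, and the whole trajectory, pins included, is invariant in law under time reversal. At each fixed time, $(\bG,\bz(t),\Pi)$ has law $\pi$.

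\section{Proof of Theorem \ref{thm:anchor}}\label{sec:anchor}

\subsection{Frustration forces memory}

This is the only place where the hypotheses $U_M\ge uM$ and \eqref{eq:nearopt} are used.

\begin{lemma}\label{lem:memory}
We have $\E\,R(\bsigma_0,\bsigma_1)\ge u^2/4$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the pins of the first step and let $\bar\bz=\bz(\tau/2)$. Given $(\bG,\bar\bz,\Pi)$, the configurations $\bsigma_0,\bsigma_1$ are i.i.d. Thus
\begin{equation}\label{eq:psd}
\E\,R(\bsigma_0,\bsigma_1)=\E\big\|\E[\phi(\bsigma_0)\mid\bG,\bar\bz,\Pi]\big\|^2 .
\end{equation}
Let $\cD_j=(\bG,\bar\bz,\Pi_{<j})$. We compare three laws on pairs (set, sign):
\begin{itemize}
\item $\mu_j$ is the law of $\Pi_j$ given $\cD_j$;
\item $\mu_j^*$ is the law of $(T,\bsigma_0^T)$ given $\cD_j$, where $T\sim\nu$ is independent of everything;
\item $\lambda$ is the product of $\nu$ and the uniform law on signs.
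\end{itemize}

\emph{The pins do not look uniform.} Take an optimizer for an instance with $M+r$ interactions and evaluate it on $M$ of them, chosen at random. This shows $U_M\le\frac{M}{M+r}U_{M+r}$, whence
\begin{equation}\label{eq:grow}
U_{M+r}\ge U_M+ur .
\end{equation}
On the other hand, generate $\Pi'_j$ from $(\cD_j,\Pi_j)$ and fresh randomness, by a maximal coupling of $\mu_j$ and $\lambda$. Given $\cD_j$, the earlier variables $\Pi'_{<j}$ are independent of $\Pi_j$. So the $\Pi'_j$ are i.i.d.\ with law $\lambda$, and independent of $(\bG,\bar\bz)$. Give them independent weights. Since $\bar\bz$ is uniform given $\bG$, we have built an instance with $M+r$ interactions and the correct distribution.

The configuration $\bsigma_0$ violates $\Pi'_j$ only if $\Pi'_j\ne\Pi_j$. By Lemma \ref{lem:rates}, each coordinate of $\bar\bz$ differs from that of $\bz(0)$ with probability at most $\tau$. Using also \eqref{eq:nearopt} and the definition of $\pi$, we get
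\[
U_{M+r}\le U_M+(\delta+s+\tau)M+\sum_{j\le r}\E\,\TV(\mu_j,\lambda).
\]
By \eqref{eq:par2}, $(\delta+s+\tau)M\le3sM\le ur/2$. Comparing with \eqref{eq:grow},
\begin{equation}\label{eq:tv1}
\sum_{j\le r}\E\,\TV(\mu_j,\lambda)\ge ur/2 .
\end{equation}

\emph{The pins look like fresh pins.} Consider two flip processes with the same starting point, one with rates $q_a$ and one with all rates equal to one. The relative entropy of the first path law with respect to the second is $\E\int\sum_a\Psi(q_a(t))\,\de t$. The second process does not depend on $\Pi$. Therefore, by Lemma \ref{lem:rates},
\[
\sum_{j\le r}I(\bar\bz;\Pi_j\mid X_0,\Pi_{<j})=I(\bar\bz;\Pi\mid X_0)\le\frac\tau2\cdot\frac rs=\frac{u^2r}8 .
\]
Given $(X_0,\Pi_{<j})$, the pin $\Pi_j$ has the law of $(T,\bsigma_0^T)$ given $\bsigma_0$. Apply Pinsker's inequality to this law and the law of $\Pi_j$ given $(X_0,\bar\bz,\Pi_{<j})$. Averaging these two laws over $X_0$ given $\cD_j$ produces $\mu_j^*$ and $\mu_j$. By convexity of $\TV$ and Cauchy--Schwarz,
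\begin{equation}\label{eq:tv2}
\sum_{j\le r}\E\,\TV(\mu_j,\mu_j^*)\le\Big(\frac r2\cdot\frac{u^2r}8\Big)^{1/2}=ur/4 .
\end{equation}

By \eqref{eq:tv1} and \eqref{eq:tv2}, some $j$ satisfies $\E\,\TV(\mu_j^*,\lambda)\ge u/4$. Finally,
\[
\TV(\mu_j^*,\lambda)=\tfrac12\sum_S\nu(S)\,\big|\E[\bsigma_0^S\mid\cD_j]\big|\le\tfrac12\big\|\E[\phi(\bsigma_0)\mid\cD_j]\big\| .
\]
Since $\cD_j$ is a function of $(\bG,\bar\bz,\Pi)$, Jensen's inequality bounds \eqref{eq:psd} below by $u^2/4$.
\end{proof}

\subsection{A window with predictable rates}

A \emph{block of level} $h$ is an interval $[j2^h\tau,(j+1)2^h\tau]\subseteq[0,L\tau]$ with $j$ an integer. A \emph{window} is a block of level $h\in[h_0,\ell)$ that is the right half of a block of level $h+1$. There are at most $L$ windows. For a window $[t_0,t_1]$ of length $\Delta$, let $\bsigma^-=\bsigma_{t_0/\tau}$, $\bsigma^+=\bsigma_{t_1/\tau}$, and
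\[
Q_a=\int_{t_0}^{t_1}q_a(t)\,\de t,\qquad Q_a^-=\int_{t_0-\Delta}^{t_0}q_a(t)\,\de t .
\]

\begin{lemma}\label{lem:window}
There is a deterministic window for which the event
\[
\cG=\Big\{R(\bsigma^-,\bsigma^+)\ge\rho,\quad\sum_a(\Delta-Q_a^-)_+\le\frac{\kappa\Delta M}{16},\quad\sum_a|Q_a-Q_a^-|\le\zeta\Delta M\Big\}
\]
has probability at least $\rho/L$.
\end{lemma}

\begin{proof}
Say that a block of level $0$ is \emph{good} if its endpoint configurations have overlap at least $\rho_0$, and if the integral of $\sum_a(1-q_a)_+$ over it is at most $\kappa\tau M/16$. Say that a block of level $h+1$ is good if both halves are good and its endpoint configurations have overlap at least $\rho_{h+1}$. Goodness is invariant under time reversal.

We claim that a block of level $h$ is good with probability at least $\rho_h$. For $h=0$, Lemma \ref{lem:memory} and $R\le1$ give $\P(R(\bsigma_0,\bsigma_1)\ge u^2/8)\ge u^2/8$. The integral condition fails with probability at most $u^2/16$, by Lemma \ref{lem:rates}. This proves the case $h=0$.

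For the induction step let $n=2^h$, and let $\cE,\cE'$ be the events that the left and right halves of $[0,2n\tau]$ are good. Given $X_n$, these halves, read outward from the middle, are i.i.d. Since $\phi(\bsigma_n)$ is a unit vector determined by $X_n$,
\[
\E\big[\one_\cE\one_{\cE'}R(\bsigma_0,\bsigma_{2n})\big]
=\E\big\|\E[\one_{\cE'}\phi(\bsigma_{2n})\mid X_n]\big\|^2
\ge\big(\E[\one_{\cE'}R(\bsigma_n,\bsigma_{2n})]\big)^2\ge\rho_h^4 .
\]
So with probability at least $\rho_h^4/2=\rho_{h+1}$, both halves are good and $R(\bsigma_0,\bsigma_{2n})\ge\rho_{h+1}$. This proves the claim.

When $[0,L\tau]$ is good, the first two conditions in $\cG$ hold for every window. It remains to show that every trajectory has a window satisfying the third. The lemma then follows by a union bound.

View $q=(q_a(t))$ as an element of $L^2$ of the uniform probability measure on $[M]\times[0,L\tau]$. Let $q^{(h)}$ be obtained by averaging each $q_a$ over the blocks of level $h$. The differences $q^{(h)}-q^{(h+1)}$ are orthogonal, and $\|q\|\le\Lambda$. By \eqref{eq:par1}, some $h\in[h_0,\ell)$ has $\|q^{(h)}-q^{(h+1)}\|^2\le\zeta^2/4$. On a block of level $h+1$, this difference has absolute value $|Q_a-Q_a^-|/(2\Delta)$, where the window is the right half. Hence some window satisfies $\sum_a|Q_a-Q_a^-|^2\le\zeta^2\Delta^2M$. Conclude by Cauchy--Schwarz.
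\end{proof}

\subsection{Comparison with product noise}

Fix the window of Lemma \ref{lem:window}. Let $\cF$ be the history up to time $t_0$, including $\bG$ and $\bsigma^-$. Define the $\cF$-measurable sets
\[
B=\{\bsigma:R(\bsigma,\bsigma^-)\ge\rho\},\qquad \cZ=\{\bz:K(\bz,B)\ge e^{-r}\}.
\]

\begin{lemma}\label{lem:product}
There is an event $\cG'\subseteq\cG$ with $\P(\cG\setminus\cG')=o(1)$ such that the following holds, for each realization of $\cF$. Let $\widehat Q$ be any vector with
\begin{equation}\label{eq:Qhat}
0\le\widehat Q_a-(Q_a^-\vee\Delta)\le1/M\qquad\text{for all }a .
\end{equation}
Then $\bz(t_0)$ times noise of intensity $\widehat Q$ lies in $\cZ$ with probability at least $e^{-1-\kappa\Delta M/8}\,\P(\cG'\mid\cF)$.
\end{lemma}

\begin{proof}
\emph{The endpoint lies in $\cZ$.} Let $\Pi$ be the pins of the last step of the window. Given everything that precedes its sampling, $\bsigma^+$ lies in $B$ with probability at most $K(\bz(t_1),B)/m(\bz(t_1),\Pi)$. By \eqref{eq:match},
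\begin{equation}\label{eq:bad1}
\P\big(\bsigma^+\in B,\ \bz(t_1)\notin\cZ\big)\le M^{-1}+M(2/e)^r=o(1).
\end{equation}

\emph{Coupling with Poisson processes.} Work conditionally on $\cF$. Let $n_a(t)$ count the flips of coordinate $a$ in $(t_0,t]$. After time $t_1$, continue the $n_a$ as independent Poisson processes of rate one. Their compensators $\Theta_a$ are continuous, strictly increasing and unbounded, and no two of the $n_a$ jump simultaneously. Under these conditions, Meyer's time change theorem \cite{BN88} states that $\cN_a=n_a\circ\Theta_a^{-1}$ are independent Poisson processes of rate one. Note that $\Theta_a(t_1)=Q_a$.

Set $\bar Q_a=Q_a^-\vee\zeta\Delta$, which lies in $[\zeta\Delta,\Lambda\Delta]$, and define
\[
D=\{a:\cN_a(Q_a)\text{ odd}\},\qquad \bar D=\{a:\cN_a(\bar Q_a)\text{ odd}\},\qquad C=\{a:\cN_a(2\Lambda\Delta)\ge1\}.
\]
Then $\bz(t_1)=\bz(t_0)^D$, and both $D$ and $\bar D$ are subsets of $C$. Moreover
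\[
|D\triangle\bar D|\le\sum_a|\cN_a(Q_a)-\cN_a(\bar Q_a)|=\sum_a\int k_a(t)\,\de n_a(t),
\]
with the predictable indicators
\[
k_a(t)=\one\{t\le t_1,\ \Theta_a(t)>\bar Q_a\}+\one\{t>t_1,\ \Theta_a(t)\le\bar Q_a\}.
\]
The compensator of the sum of integrals is $\sum_a|Q_a-\bar Q_a|$, which never exceeds $\Lambda\Delta M$. So the compensated sum is centered with variance at most $\Lambda\Delta M$. Also $|C|$ is binomial with mean at most $2\Lambda\Delta M$. By Chebyshev's inequality, with probability $1-O(1/M)$,
\begin{equation}\label{eq:bad2}
|D\triangle\bar D|\le\sum_a|Q_a-\bar Q_a|+\zeta\Delta M,\qquad |C|\le4\Lambda\Delta M .
\end{equation}
Let $\cG'$ be the intersection of $\cG$, the event \eqref{eq:bad2}, and $\{\bz(t_1)\in\cZ\}$. By \eqref{eq:bad1}, $\P(\cG\setminus\cG')=o(1)$. On $\cG'$ we have $|D\triangle\bar D|\le d:=3\zeta\Delta M$.

\emph{Removing the discrepancy.} Let $\cS=\{A\subseteq[M]:\bz(t_0)^A\in\cZ\}$. On $\cG'$, the set $\bar D$ is within Hamming distance $d$ of a member of $\cS$ that is contained in $C$. Given $C$, the elements $a\in C$ belong to $\bar D$ independently, with probabilities
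\[
\frac{1-e^{-2\bar Q_a}}{2(1-e^{-2\Lambda\Delta})}\in\Big[\frac{\zeta}{4\Lambda},\frac59\Big].
\]
Here we used $\Lambda\Delta\le1/10$. Changing at most $d$ elements therefore changes the probability of a subset of $C$ by a factor at most $(4\Lambda/\zeta)^d$. When $|C|\le4\Lambda\Delta M$, a Hamming ball of radius $d$ among the subsets of $C$ has size at most $(4e\Lambda\Delta M/d)^d\le(4\Lambda/\zeta)^d$. Summing over the centers and averaging over $C$,
\[
\P(\cG'\mid\cF)\le(4\Lambda/\zeta)^{2d}\,\P(\bar D\in\cS\mid\cF)\le e^{\kappa\Delta M/16}\,\P(\bar D\in\cS\mid\cF),
\]
by \eqref{eq:par1}.

\emph{Raising the intensities.} Flipping $\bar D$ is the same as applying noise of intensity $\bar Q$. Noise of intensity $\widehat Q$ is the product of this noise and an independent one of intensity $\widehat Q-\bar Q\ge0$. The latter is trivial with probability at least
\[
\exp\Big(-\sum_a(\widehat Q_a-\bar Q_a)\Big)\ge\exp\Big(-1-\sum_a(\Delta-Q_a^-)_+\Big).
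\]
The last sum is $\cF$-measurable. It is at most $\kappa\Delta M/16$ whenever $\P(\cG'\mid\cF)>0$. Multiplying the two bounds proves the lemma.
\end{proof}

\subsection{Sampling the anchor}

The process can be simulated with few calls to $\cA$. The following lemma is proved in Appendix \ref{app:sim}.

\begin{lemma}\label{lem:sim}
Given $\bG$ and a window, a procedure using $2^rN^{O(1)}$ operations and calls to $\cA$ can be coupled with the process up to time $t_0$ so that, with probability $1-o(1)$, it returns $\bz(t_0)$, $\bsigma^-$ and a vector $\widehat Q$ satisfying \eqref{eq:Qhat}. It always returns a vector with $\widehat Q_a\ge\Delta$.
\end{lemma}

The procedure of Theorem \ref{thm:anchor} picks a window uniformly at random and runs this simulation. It outputs $\bsigma_*=\bsigma^-$, and $\bb_*$ equal to $\bz(t_0)$ times noise of intensity $(\widehat Q_a-\Delta+s)_a$. By \eqref{eq:r}, $r\le\kappa(\min\cH)M/4$, so the cost is as claimed.

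With probability at least $1/L$ the procedure picks the window of Lemma \ref{lem:window}. Let $\Delta$ be the length of that window, and let $\eta=(1-e^{-2\Delta})/2\in\cH$. Then $\be$ is noise of intensity $\Delta$. Suppose this window is picked, and let $\cE_{\rm sim}$ be the event that the simulation is correct.

On $\cE_{\rm sim}$, the vector $\bb_*\be$ is $\bz(t_0)$ times noise of intensity $\widehat Q$, followed by noise of intensity $s$. If the first noise leads to $\cZ$, then by the definition of $K$ the output of $\cA$ lies in $B$ with probability at least $e^{-r}\ge e^{-\kappa\Delta M/8}$. Given $\cF$, the simulation is independent of the future of the process. Hence Lemma \ref{lem:product} gives
\[
\P\big(R(\cA(\bG,\bb_*\be),\bsigma_*)\ge\rho\mid\bS\big)\ge L^{-1}e^{-1-\kappa\Delta M/4}\;\P(\cG'\cap\cE_{\rm sim}\mid\bS).
\]
For large $N$ we have $\P(\cG'\cap\cE_{\rm sim})\ge\rho/(2L)=2c$. So the last factor is at least $c$ with probability at least $c$ over $\bS$. On this event the right side exceeds $e^{-\kappa\Delta M/2}\ge e^{-\kappa\eta M}$ for large $N$. This proves \eqref{eq:anchor}.\qed

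\section{Proofs of Theorems \ref{thm:main} and \ref{thm:reduction}}\label{sec:reduction}

\subsection{Boosting the success probability}

Let $\mathsf T_\gamma$ be the operator on a finite product probability space that resamples each coordinate independently with probability $\gamma\in(0,1)$. Reverse hypercontractivity \cite[Corollary 1.11]{MOS13}, with exponents $0$ and $\gamma$, states that for positive $g$
\begin{equation}\label{eq:rhc}
\E\log\mathsf T_\gamma g\ge\gamma^{-1}\log\E g^\gamma .
\end{equation}
It extends to non-negative $g$ by taking limits.

\begin{lemma}\label{lem:boost}
For each $\delta\in(0,1)$ there is $\eps>0$ such that any algorithm running in time $2^{\eps N}$ can be turned into an algorithm $\cA$ running in time $2^{\delta N}$ with two properties. First, \eqref{eq:nearopt} holds for each large $N$ at which \eqref{eq:weak} holds. Second, for all $\bG,\bb,\bx$, the configuration $\bx\,\cA(\bG,\bb\,\bx^\bS)$ has the same law as $\cA(\bG,\bb)$.
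\end{lemma}

\begin{proof}
Fix a rational $\gamma\in(0,\delta/8]$. Let $g\in[0,1]$ be the probability of the event in \eqref{eq:weak} given the instance, as a function of the $M$ interactions. Since $g^\gamma\ge g$, \eqref{eq:rhc} gives $\E[-\log_2\mathsf T_\gamma g]\le\eps N/\gamma$. By Markov's inequality, $\mathsf T_\gamma g\ge2^{-\eps N/\gamma^2}$ with probability at least $1-\gamma$.

Run the given algorithm on $\lceil N2^{\eps N/\gamma^2}\rceil$ independent resamplings of the instance, and keep the output that is best for the original $H_N$. A resampling touches more than $2\gamma M$ interactions with probability at most $e^{-\gamma M/3}$. For small $\eps$ this is below $\frac12 2^{-\eps N/\gamma^2}$. So with probability at least $1-2\gamma$, some run succeeds on an instance that differs from the original in at most $2\gamma M$ interactions. In that case the output has
\[
H_N\ge N\,\E\,\OPT_N-\eps N-4\gamma M .
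\]
Since $|H_N|\le M$ always, we get $\E H_N\ge N\,\E\,\OPT_N-\eps N-8\gamma M$. Equivalently, $\E V\le U_M+\eps N/2+4\gamma M$. For small $\eps$ this gives \eqref{eq:nearopt} and the time bound.

Call this algorithm $\cA_0$, and set $\cA(\bG,\bb)=\bg\,\cA_0(\bG,\bb\,\bg^\bS)$ with $\bg$ uniform in $\Sigma_N$. This leaves $\E V$ unchanged. The second property follows by replacing $\bg$ with $\bx\bg$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reduction}}

We may assume $\kappa<\alpha$. Choose $u\in(0,1/2]$ with $U_M\ge uM$ for large $N$. Apply Theorem \ref{thm:anchor} with $\kappa_1=\kappa/(3\alpha)$ in place of $\kappa$, obtaining $\rho$ and $c$. Decrease $\eta_*$ so that
\begin{equation}\label{eq:etastar}
\eta_*\le1/4,\qquad\kappa\eta_*\le\rho^2(\alpha'-\alpha)/32 .
\end{equation}
This is possible because $\rho$ does not depend on $\eta_*$. Theorem \ref{thm:anchor} now provides $\delta$ and $\cH$. Let $\eps$ and $\cA$ be given by Lemma \ref{lem:boost}, applied with $\min\{\delta,\kappa(\min\cH)/4\}$.

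The test splits the samples into the first $M$ and the remaining $M'=\lfloor\alpha'N\rfloor-M$, and proceeds as follows.
\begin{enumerate}
\item Attach independent weights to the first $M$ sets to form $\bG$, and sample $(\bb_*,\bsigma_*)$.
\item Compute $\bsigma=\cA(\bG,\bb_*\by_{\le M})$.
\item Accept if $\sum_{a>M}y_a(\bsigma\bsigma_*)^{S_a}\ge\rho M'/4$.
\end{enumerate}
For each $\eta\in\cH$, it runs in time at most $e^{\kappa\eta N/3}\,2^{\kappa\eta N/4}N^{O(1)}\le2^{\kappa\eta N}$. Since $\cH$ is finite, a single $\eta\in\cH$ satisfies the conclusion of Theorem \ref{thm:anchor} for infinitely many $N$. We restrict to these $N$.

Let $\beta=e^{-\rho^2M'/32}$. On uniform labels the terms in step 3 are independent uniform signs. By Hoeffding's inequality, the test accepts with probability at most $\beta$, for every hypergraph.

On LPN labels, Lemma \ref{lem:boost} shows that $\bx\bsigma$ has the conditional law of $\cA(\bG,\bb_*\be_{\le M})$. Thus, with probability at least $c$ over the hypergraph, the event
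\[
\cE=\{R(\bx\bsigma,\bsigma_*)\ge\rho\}
\]
has conditional probability at least $e^{-\kappa\eta N/3}$. Now condition on $\bx$ and on steps 1 and 2. The terms in step 3 are then i.i.d.\ signs with mean $(1-2\eta)R(\bx\bsigma,\bsigma_*)$, which is at least $\rho/2$ on $\cE$. So the probability that $\cE$ occurs and the test rejects is at most $\beta$. By Markov's inequality, its conditional probability given the hypergraph is at most $N\beta$, outside a set of hypergraphs of probability $1/N$.

Consequently, with probability at least $c/2$ over the hypergraph, the advantage is at least
\[
e^{-\kappa\eta N/3}-(N+1)\beta\ge2^{-\kappa\eta N}
\]
for large $N$, where we used \eqref{eq:etastar}.\qed

\subsection{Proof of Theorem \ref{thm:main}}

For $(a)$, use Gaussian elimination to satisfy the first $\lfloor(\alpha-\eps/3)_+N\rfloor$ interactions. This is possible with high probability. The output has $H_N\ge\sum_aw_a-\eps N\ge N(\OPT_N-\eps)$ for large $N$.

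For $(b)$, we first check frustration. With high probability the $2$-core has at least $\omega N$ more edges than vertices. The incidence matrix then has rank at most $M-\omega N$ over $\mathbb F_2$, so $\bsigma^\bS$ takes at most $2^{M-\omega N}$ values. Choose $\gamma>0$ so small that Hamming balls of radius $\gamma M$ in $\{\pm1\}^M$ have size at most $2^{\omega N/2}$. With high probability, $\bb$ is then at distance more than $\gamma M$ from every $\bsigma^\bS$. The weights are bounded away from zero, so the model is frustrated.

Apply Theorem \ref{thm:reduction} with $\kappa=c_*/2$ and with $\eta_*$ from Assumption \ref{ass:lpn}, and call the resulting constant $\eps_1$. The conclusion of that theorem contradicts the assumption. Hence, for any algorithm running in time $2^{\eps_1N}$, the inequality \eqref{eq:weak} with $\eps=\eps_1$ fails for all large $N$. Changing one interaction changes $N\,\OPT_N$ by at most $2$, so the bounded differences inequality gives
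\[
\P\big(H_N(\bsigma)/N\ge\OPT_N-\eps_1/2\big)\le2^{-\eps_1N}+e^{-\eps_1^2N/(8\alpha)} .
\]
Any sufficiently small $\eps>0$ therefore satisfies the claim.\qed

\appendix
\section{Simulation: Proof of Lemma \ref{lem:sim}}\label{app:sim}

The initial state is sampled with one call to $\cA$, and the pins are sampled directly. To realize the dynamics, generate proposal times at rate $\Lambda M$. At each of them choose a uniform coordinate $a$, and flip it with probability $q_a/\Lambda$. Each such update preserves $f_\Pi$, and the proposal times are independent of the updates. So every pair $(\bz,\Pi)$ that is visited has law $\pi$, conditionally on the proposal times.

With probability $1-o(1)$ there are $O(M)$ proposals. By \eqref{eq:match} and a union bound, with probability $1-o(1)$ all visited pairs satisfy
\[
m(\bz,\Pi)\ge2^{-r}M^{-3}.
\]
Flipping one coordinate of $\bz$ changes $K(\bz,\cdot)$, and hence $m(\bz,\Pi)$, by a factor at most $2/s$. This follows from the smoothing in the definition of $K$.

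At such a pair, $2^rM^{O(1)}$ samples from $K(\bz,\cdot)$ and from each $K(\bz^a,\cdot)$ suffice for two tasks, with failure probability at most $M^{-3}$. The first is to estimate $m(\bz,\Pi)$ and all $m(\bz^a,\Pi)$ within relative error $M^{-3}$, by the Chernoff bound. The second is to draw the next configuration exactly, by rejection. Since $\psi$ is Lipschitz and its arguments are at most $2/s$, all rates are then known within $O(M^{-3})$.

Run the simulation with the estimated rates, using the same proposals and the same uniform variables as the exact process. All flip decisions agree with probability $1-o(1)$. Integrating the estimated rates gives each $Q_a^-$ within $1/(2M)$. Let $\widehat Q_a$ be the maximum of this estimate and $\Delta$, plus $1/(2M)$. Then \eqref{eq:Qhat} holds. If the budget of proposals or samples is exceeded, stop and return arbitrary values with $\widehat Q_a=\Delta$.\qed

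\end{document}
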